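# A proper class of localizing subcategories in stable homotopy theory

Claude

*Autonomous unpublished manuscript*

### Introduction

Let $\mathrm{SH}$ be the stable homotopy category. A class of spectra is *localizing* if it is closed under desuspension, cofibers and arbitrary wedges. To describe these classes is to say when one spectrum can be built from another. For finite spectra and finite constructions, Hopkins and Smith [13] gave a complete answer. For arbitrary spectra, the main general result is Ohkawa's [22]: the Bousfield classes, which are the classes of acyclics of homology theories, form a set.

More is known in algebra. Neeman [21] showed that the localizing subcategories of the derived category of a commutative noetherian ring correspond to sets of prime ideals. For a finite group, Quillen's description of the cohomology ring [26] began a line of work that led to the classification by Benson, Iyengar and Krause [4] of the localizing tensor ideals of modular representations.

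The mod 2 Steenrod algebra $A$ lies between these two subjects. Palmieri [23] proved the analogue of Quillen's theorem for $A$, guided by a category $\mathrm{Stable}(A)$ that imitates $\mathrm{SH}$. He hoped that the structure theorems of group theory would follow, and that they would bear on topology. For localizing subcategories the expectations were precise. Hovey and Palmieri [17, 9.1] conjectured that every localizing subcategory of spectra is a Bousfield class. Hovey [14] had conjectured this for the acyclics of a cohomology theory. The axiomatic theory of Hovey, Palmieri and Strickland [18] left open three weaker questions:

- Is there only a set of localizing subcategories? (See also [16].)
- Is each of them the kernel of a localization functor?
- Do they correspond to the colocalizing subcategories under orthogonality?

Casacuberta, Gutiérrez and Rosický [5] answered the last two positively under Vopěnka's principle, a large cardinal axiom, and asked whether such an axiom is needed.

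We settle these problems, for spectra and for $\mathrm{Stable}(A)$. There is a proper class of localizing subcategories, and both conjectures are false. A positive answer to either of the last two questions is *equivalent* to Vopěnka's principle. On the other hand, if we work modulo nilpotence, as Quillen and Palmieri do, then only a set of localizing subcategories of spectra remains.

The proof has two parts. We first find a countable noncommutative ring $U$ whose module category has a proper class of abelian subcategories closed under extensions and sums. We then construct a homology theory with values in $U$-modules which realizes, up to multiplicity, every $U$-module killed by a given prime. The second step manufactures matrix units out of commuting nilpotent elements. For spectra these come from the classes $v_n$ in complex cobordism. For the Steenrod algebra they come from Palmieri's formula for the action of $A$ on the cohomology of an elementary sub-Hopf algebra.

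# 1. Results

Fix a prime $p$. Throughout, $\mathcal T$ denotes one of the following compactly generated triangulated categories:

(i) $\mathrm{SH}$, or the category of $p$-local spectra;

(ii) $\mathrm{Stable}(A)$, the homotopy category of complexes of injective graded comodules over the dual $A_*$ of $A$ (here $p=2$);

(iii) the derived category of the ring $\mathbf F_p[x_1,x_2,\ldots]$.

*Notation.* A full triangulated subcategory is *localizing* if it is closed under coproducts, and *colocalizing* if it is closed under products. In either case it is closed under retracts. For a class $\mathcal X$ of objects, $\mathrm{loc}(\mathcal X)$ is the smallest localizing subcategory containing $\mathcal X$. We put
$$\mathcal X^\perp=\{Z \mid [X,Z]_*=0 \text{ for all } X\in\mathcal X\},$$
and define ${}^\perp\mathcal X$ dually. A *cohomological Bousfield class* is a class ${}^\perp Z$ with $Z$ a single object. Localization functors are always exact.

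*Definition* 1.1.

(a) A family of objects $(X_i)_{i\in I}$ is *independent* if no $X_i$ lies in $\mathrm{loc}(X_j\mid j\ne i)$.

(b) A *graph* is a set with a binary relation, whose members are called edges. A homomorphism is a function taking edges to edges. A class of graphs is *rigid* if the only homomorphisms between its members are identity maps. *Vopěnka's principle* asserts that every rigid class is a set.

*Remark.*

(a) There are rigid sets of nonempty graphs of every cardinality. Indeed, every small discrete category embeds fully in the category of graphs; see [30] and [1, 2.65].

(b) Vopěnka's principle fails if there are no measurable cardinals, for instance in the constructible universe. It is consistent relative to the existence of a huge cardinal. See [1, Chapter 6 and Appendix].

The following is the principal theorem of the paper. It needs no axioms beyond ZFC.

THEOREM 1.2. *The category $\mathcal T$ contains independent families of every cardinality. In particular, its localizing subcategories do not form a set, even if one counts only those generated by a single object.*

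COROLLARY 1.3. *The category $\mathcal T$ has a proper class of nonisomorphic localization functors, of colocalizing subcategories, and of cohomological Bousfield classes. Both in $\mathrm{SH}$ and $p$-locally, there is a cohomology theory whose acyclics are not the acyclics of any homology theory.*

The last statement disproves the conjectures of Hovey and of Hovey and Palmieri. Our second theorem concerns the two remaining questions.

THEOREM 1.4. *For each of the categories $\mathcal T$, the following are equivalent.*

(a) *Vopěnka's principle holds.*

(b) *Every localizing subcategory is generated by a set of objects.*

(c) *Every localizing subcategory is the kernel of a localization functor.*

(d) *Every localizing subcategory is of the form ${}^\perp\mathcal Z$ for some class $\mathcal Z$.*

(e) *The operations $(-)^\perp$ and ${}^\perp(-)$ are inverse bijections between localizing and colocalizing subcategories.*

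That (a) implies the other statements is the theorem of [5]. The converse is new.

The closest earlier results known to us are these. Stevenson [29] found localizing subcategories that are not Bousfield classes over certain absolutely flat rings, and Wolcott [31] found one in the $H\mathbf F_p$-local category. Casacuberta and Neeman [6] gave a localizing subcategory with no localization functor, in a triangulated category that is not compactly generated. Casacuberta, Scevenels and Smith [7] showed that large cardinals affect the theory of localizations of spaces. We know of no earlier example of a compactly generated category with a proper class of localizing subcategories.

Call a localizing subcategory $\mathcal L$ of spectra *radical* if $X\wedge X\in\mathcal L$ implies $X\in\mathcal L$; compare [3]. The behavior above disappears among radical subcategories.

THEOREM 1.5. *Every radical localizing subcategory of $\mathrm{SH}$ is generated by telescopes of sequences of finite spectra. Hence there are at most $2^{2^{\aleph_0}}$ of them, and each is the kernel of a localization functor.*

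Finally, our constructions let us transfer to spectra two results which Dwyer and Palmieri [11] proved for a truncated polynomial algebra. We owe to their paper the idea of forming telescopes along infinitely many independent nilpotent elements.

THEOREM 1.6.

(a) *There are exactly $2^{2^{\aleph_0}}$ Bousfield classes of spectra.*

(b) *There is a spectrum $T$ whose smash powers $T^{\wedge j}$, $j\ge1$, have pairwise distinct Bousfield classes.*

Part (b) contradicts the prediction in [17, §3] that these classes stabilize at $j=2$.

Sections 2 and 3 are algebraic. The first constructs abelian subcategories from certain classes of modules, and the second constructs such classes from graphs. In Section 4 we reduce Theorems 1.2 and 1.4 to the existence of a *paired system* in $\mathcal T$, and in Section 5 we exhibit one. Section 6 proves Theorems 1.5 and 1.6. We do not decide whether large cardinals are needed to show that every colocalizing subcategory is the image of a localization functor.

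*Convention.* Statements that quantify over classes are read in Gödel–Bernays set theory with global choice, which is conservative over ZFC. We put $\mathbf N=\{0,1,2,\ldots\}$. Modules are left modules, and tensor products are over $\mathbf Z$ unless marked otherwise. We write $V^I$ and $V^{(I)}$ for the product and the direct sum of copies of $V$.

## 2. Modules over a ring of infinite matrices

In this section we introduce the ring $U$ and show that certain classes of $U$-modules are closed under kernels and cokernels.

Let $K$ be the nonunital ring of $\mathbf N\times\mathbf N$ integer matrices with finitely many nonzero entries, with matrix units $e_{ij}$. Let $U=\mathbf Z\oplus K$ be the result of adjoining a unit. If $m$ is an element of a $U$-module $M$, its *coordinates* are the elements
$$m_i=e_{0i}m\in e_{00}M .$$
Module maps preserve coordinates. An element $m\in KM$ has only finitely many nonzero coordinates, and it equals $\sum_i e_{i0}m_i$.

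*Definition* 2.1.

(a) A module $M$ is *separated* if every element with only finitely many nonzero even coordinates lies in $KM$.

(b) A module $M$ is *complete* if for every sequence $v_0,v_1,\ldots$ in $e_{00}M$ there is an $m\in M$ with $m_{2n}=v_n$ for all $n$.

(c) A class $\mathcal B$ of modules is *admissible* if its members are nonzero, separated, complete and killed by $p$, and every nonzero map between members is an automorphism of a single member.

(d) A *$\mathcal B$-filtration* of $M$ is an increasing chain of submodules $(M_\alpha)_{\alpha\le\sigma}$, indexed by ordinals, with the following properties. We have $M_0=0$ and $M_\sigma=M$; at limit ordinals $M_\mu=\bigcup_{\alpha<\mu}M_\alpha$; and each $\mathrm{gr}_\alpha M=M_{\alpha+1}/M_\alpha$ is zero or isomorphic to a member of $\mathcal B$. We write $\mathrm{Filt}(\mathcal B)$ for the class of modules having such a filtration.

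In a separated module, an element all of whose coordinates vanish is zero.

THEOREM 2.2. *If $\mathcal B$ is admissible, then $\mathrm{Filt}(\mathcal B)$ is closed under direct sums, extensions, and kernels and cokernels of maps between its members.*

For finite filtrations this is Ringel's process of simplification [27]. The difficulty is at limit ordinals, and it is there that separatedness and completeness are used.

LEMMA 2.3. *If $\mathcal B$ is admissible, every module in $\mathrm{Filt}(\mathcal B)$ is separated.*

*Proof.* A union of a chain of separated modules is separated, so it suffices to treat extensions. Suppose that $N\subseteq M$ and $M/N$ are separated, and that $m\in M$ has finitely many nonzero even coordinates. The image of $m$ lies in $K(M/N)$, so $m-m'\in N$ for some $m'\in KM$. The element $m-m'$ also has finitely many nonzero even coordinates, so it lies in $KN$. Hence $m\in KM$. □

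The next proof is a diagonal argument in the style of Chase [8].

LEMMA 2.4. *Let $\mathcal B$ be admissible, let $(M_\alpha)$ be a $\mathcal B$-filtration of $M$, and let $\phi:C\to M$ be a nonzero map with $C\in\mathcal B$. Then for some $\alpha$ we have $\phi(C)\subseteq M_{\alpha+1}$, and the induced map $C\to\mathrm{gr}_\alpha M$ is an isomorphism.*

*Proof.* Each quotient $M/M_\alpha$ lies in $\mathrm{Filt}(\mathcal B)$, and so is separated. For $v\in e_{00}C$, let $h(v)$ be the least $\alpha$ with $\phi(v)\in M_\alpha$. This ordinal is zero or a successor.

We claim that $h$ takes only finitely many values. Otherwise choose $v_n$ with $h(v_0)<h(v_1)<\cdots$, and let $\mu$ be the supremum of these ordinals. By completeness there is a $c\in C$ with $c_{2n}=v_n$. The even coordinates of $\phi(c)$ vanish in $M/M_\mu$, so $\phi(c)\in KM+M_\mu$. Since $\mu$ is a limit ordinal, $\phi(c)\in KM+M_\beta$ for some $\beta<\mu$. Taking coordinates, we find that $\phi(v_n)\in M_\beta$ for all large $n$. This contradicts the choice of the $v_n$.

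Let $\lambda$ be the largest value of $h$. For every $c\in C$, all coordinates of $\phi(c)$ vanish in $M/M_\lambda$. Hence $\phi(C)\subseteq M_\lambda$. Since $\phi\neq0$, we have $\lambda=\alpha+1$ for some $\alpha$. The map $C\to\mathrm{gr}_\alpha M$ is nonzero, so it is an isomorphism by admissibility. □

*Proof of Theorem* 2.2. For sums and extensions one concatenates filtrations.

Fix a $\mathcal B$-filtration of $M$. For a submodule $N$, let $\mathrm{gr}_\alpha N$ be the image of $N\cap M_{\alpha+1}$ in $\mathrm{gr}_\alpha M$. Call $N$ *compatible* if each $\mathrm{gr}_\alpha N$ is zero or all of $\mathrm{gr}_\alpha M$. The images of the $M_\alpha$ filter $M/N$ with factors $\mathrm{gr}_\alpha M/\mathrm{gr}_\alpha N$, so they form a $\mathcal B$-filtration when $N$ is compatible. We record three facts.

(1) The union of a chain of compatible submodules is compatible.

(2) If $N\subseteq N'$, with $N$ compatible in $M$ and $N'/N$ compatible in $M/N$, then $N'$ is compatible. This holds because $\mathrm{gr}_\alpha(N'/N)=\mathrm{gr}_\alpha N'/\mathrm{gr}_\alpha N$.

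(3) A map to $M$ from a member of $\mathcal B$ is zero or injective, and its image is compatible. Indeed, in Lemma 2.4 we have $\phi(C)\cap M_\alpha=0$ and $M_{\alpha+1}=M_\alpha\oplus\phi(C)$.

Now let $f:L\to M$ be a map, and let $(L_\beta)$ be a $\mathcal B$-filtration of $L$. We show by induction that $f(L_\beta)$ is compatible. At limit ordinals we use (1). At a successor we apply (3) to
$$f_\beta:\mathrm{gr}_\beta L\to M/f(L_\beta),$$
and then use (2). Thus $f(L)$ is compatible, and $\operatorname{coker}f\in\mathrm{Filt}(\mathcal B)$.

The submodules $L_\beta\cap\ker f$ filter $\ker f$ with factors $\ker f_\beta$. By (3), each factor is zero or $\mathrm{gr}_\beta L$. Hence $\ker f\in\mathrm{Filt}(\mathcal B)$. □

## 3. Admissible classes from graphs

In this section we construct large admissible classes. For an $\mathbf F_p$-vector space $V$, put $\overline V=V^{\mathbf N}/V^{(\mathbf N)}$. Given a linear endomorphism $\theta$ of $\overline V$, define
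$$M(V,\theta)=\{m\in V^{\mathbf N}\mid [m_1,m_3,m_5,\ldots]=\theta[m_0,m_2,m_4,\ldots]\}.$$
The ring $U$ acts on $V^{\mathbf N}$ by matrix multiplication. The subgroup $M(V,\theta)$ contains $V^{(\mathbf N)}$, so it is a submodule, and the coordinates of its elements are the usual ones. It is separated and complete. Taking even coordinates gives an exact sequence of $U$-modules
$$(*)\qquad 0\to V^{(\mathbf N)}\to M(V,\theta)\to\overline V\to0,$$
in which $K$ acts as zero on $\overline V$.

THEOREM 3.1. *Let $\mathcal G$ be a rigid class of nonempty graphs. To each sequence $\mathbf G=(G_0,G_1,\ldots)$ in $\mathcal G$ one can assign a module $M_{\mathbf G}=M(V_{\mathbf G},\theta_{\mathbf G})$, with*
$$\dim V_{\mathbf G}=\sum_n|G_n|^{\aleph_0},$$
*so that $\operatorname{End}_U(M_{\mathbf G})=\mathbf F_p$ and $\operatorname{Hom}_U(M_{\mathbf G},M_{\mathbf G'})=0$ for $\mathbf G\ne\mathbf G'$. In particular, these modules form an admissible class.*

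We need two lemmas. The first says that $\theta$ can encode continuum many operators on $V$. The space $\overline{\mathbf F_p}=\mathbf F_p^{\mathbf N}/\mathbf F_p^{(\mathbf N)}$ has dimension $2^{\aleph_0}$; fix a basis $(\zeta_t)_{t\in\mathbf R}$ of it.

LEMMA 3.2. *Given linear operators $(\rho_t)_{t\in\mathbf R}$ on $V$, there is an endomorphism $\theta$ of $\overline V$ with $\theta(\zeta_t\otimes v)=\zeta_t\otimes\rho_tv$. If $(V',\rho'_t,\theta')$ is another such triple, then every module map $M(V,\theta)\to M(V',\theta')$ is given coordinatewise by a linear map $f:V\to V'$ with $f\rho_t=\rho'_tf$ for all $t$.*

*Proof.* The natural map $\overline{\mathbf F_p}\otimes V\to\overline V$ is injective, as one sees by applying linear functionals on $V$. So the formula defines $\theta$ on a subspace, and we extend it arbitrarily.

A module map $\phi$ restricts to a linear map $f$ on $e_{00}M(V,\theta)=V$, and $\phi(m)_i=f(m_i)$. Every element of $\overline V$ is the even part of some $m$, so $\overline f\theta=\theta'\overline f$. Evaluating on $\zeta_t\otimes v$ gives $f\rho_tv=\rho'_tfv$. □

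For a graph $G$, let $\mathbf F_p[G^{\mathbf N}]$ be the vector space whose basis is the set of functions $g:\mathbf N\to G$. Each function $\sigma:\mathbf N\to\mathbf N$ acts on it by $g\mapsto g\sigma$. Let $\epsilon$ be the operator that fixes $g$ if $(g(0),g(2))$ is an edge, and kills $g$ otherwise. The use of countable families in the next lemma is an idea of Przeździecki [25].

LEMMA 3.3. *Let $G$ be nonempty. A linear map $f:\mathbf F_p[G^{\mathbf N}]\to\mathbf F_p[G'^{\,\mathbf N}]$ commuting with $\epsilon$ and with every $\sigma$ is a finite linear combination of maps induced by graph homomorphisms $G\to G'$.*

*Proof.* Let $\ell(g)$ be the number of basis elements occurring in $f(g)$. Then $\ell(g\sigma)\le\ell(g)$. Any countably many basis elements have the form $g\sigma_n$ for a single $g$, so $\ell$ is bounded. Let its maximum $r$ be attained at $g_0$, and write
$$f(g_0)=\sum_{j=1}^r c_jh_j,$$
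with the $h_j$ distinct and the $c_j$ nonzero.

Write $g*g_0$ for the function with values $g(n)$ at $2n$ and $g_0(n)$ at $2n+1$. The element $f(g*g_0)$ has at most $r$ terms, and restricting it to the odd positions gives $f(g_0)$. Therefore
$$f(g*g_0)=\sum_{j=1}^r c_j\,\psi_j(g)*h_j$$
for unique functions $\psi_j(g):\mathbf N\to G'$.

Applying $\sigma$ in the even positions only, we get $\psi_j(g\sigma)=\psi_j(g)\sigma$. Taking $\sigma$ constant shows that $\psi_j(g)(n)$ is a function of $g(n)$ alone, independent of $n$. So $\psi_j(g)=\phi_j\circ g$ for a function $\phi_j:G\to G'$.

If $(g(0),g(1))$ is an edge, then $\epsilon$ fixes $g*g_0$. It therefore fixes every term of $f(g*g_0)$, so each $\phi_j$ is a homomorphism. Finally, restricting to the even positions gives $f(g)=\sum_j c_j\,\phi_j\circ g$. □

*Proof of Theorem* 3.1. Let $V_{\mathbf G}=\bigoplus_n\mathbf F_p[G_n^{\mathbf N}]$. Equip it with the projections onto the summands, with the operators $\sigma$ and $\epsilon$ acting on each summand, and with an operator $\tau$ sending every basis element to one chosen basis element of the zeroth summand. These operators are indexed by a set of cardinality $2^{\aleph_0}$ that does not depend on $\mathbf G$. Lemma 3.2 provides $\theta_{\mathbf G}$.

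A map $M_{\mathbf G}\to M_{\mathbf G'}$ comes from a linear map $f$ commuting with all these operators. In particular $f$ preserves the summands. By Lemma 3.3 and rigidity, $f$ is a scalar $c_n$ on the $n$th summand if $G_n=G'_n$. It vanishes on that summand otherwise, and we then put $c_n=0$. Apply the equation $f\tau=\tau f$ to a basis element of the $n$th summand, and add up the coefficients on each side. This gives $c_0=c_n$. Thus $f$ is a scalar, and it is zero unless $\mathbf G=\mathbf G'$. □

## 4. Reduction of Theorems 1.2 and 1.4

In this section we isolate the property of $\mathcal T$ that we need, and deduce the two theorems from it.

It is convenient to forget gradings by summing over all degrees. Thus a *homology theory* will mean a homological functor $H$ on $\mathcal T$ that preserves coproducts, together with a natural isomorphism $H\Sigma\cong H$. An *operation* is a natural endomorphism of $H$ commuting with this isomorphism. A homology theory takes the telescope of a sequence to the colimit of its values.

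*Definition* 4.1. A *paired system* in $\mathcal T$ consists of a homology theory $H$ with values in abelian groups, objects $E_0,E_1,\ldots$ with $pH(E_n)=0$, and, for each $n\ge1$, two maps $a_{n1},a_{n2}:E_{n-1}\to E_n$ and two operations $b_{n1},b_{n2}$. We require that
$$b_{nj}\circ H(a_{ni})=\delta_{ij}\,w_n$$
for some homomorphisms $w_n:H(E_{n-1})\to H(E_n)$, and that the colimit $\Omega$ of the groups $H(E_n)$ along the $w_n$ be nonzero.

THEOREM 4.2. *Each of the categories $\mathcal T$ has a paired system.*

We prove this in Section 5. A paired system connects $\mathcal T$ with the ring $U$ in the following way.

PROPOSITION 4.3. *Suppose that $\mathcal T$ has a paired system. Then there is a homology theory $\Phi$ on $\mathcal T$ with values in $U$-modules, and for each $U$-module $M$ killed by $p$ there is an object $X(M)$, such that*
$$\Phi(X(M))\cong M\otimes\Omega .$$
*Thus $\Phi(X(M))$ is a direct sum of one or more copies of $M$.*

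*Proof.* We begin by enlarging the system. Composing $k$ consecutive stages gives $2^k$ maps and $2^k$ operations. By the naturality of operations,
$$b_{n+1,j'}\,b_{nj}\,H(a_{n+1,i'}\,a_{ni})=\delta_{i'j'}\delta_{ij}\,w_{n+1}w_n,$$
and similarly for longer composites. Group the stages into blocks of lengths $1,2,3,\ldots$, keep $k+1$ of the $2^k$ pairs in the $k$th block, and renumber. We may then assume that we have $a_{ki}$ and $b_{ki}$ for $0\le i\le k$, with $b_{kj}H(a_{ki})=\delta_{ij}w_k$. The group $\Omega$ is unchanged.

Next we express $M$ as a colimit. For $k\ge1$ put
$$u_{ki}=e_{i0},\quad u'_{ki}=e_{0i}\quad(0\le i<k),\qquad u_{kk}=u'_{kk}=1-\sum_{i<k}e_{ii}.$$
Let $U_k$ be the subring spanned by $1$ and the $e_{ij}$ with $i,j<k$. These subrings increase to $U$. We have
$$\sum_i u_{ki}u'_{ki}=1,\qquad \sum_i vu_{ki}\otimes u'_{ki}=\sum_i u_{ki}\otimes u'_{ki}v\quad(v\in U_k).$$
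For $v=e_{rs}$, both sides of the second identity equal $e_{r0}\otimes e_{0s}$. Define an endomorphism of the $U$-module $U\otimes M$ by
$$c_k(u\otimes m)=\sum_i uu_{ki}\otimes u'_{ki}m .$$
The second identity gives $c_k(uv\otimes m)=c_k(u\otimes vm)$ for $v\in U_k$. Together with the first, this gives $c_kc_l=c_k$ for $l\le k$.

The action map $\mu:U\otimes M\to M$ is onto and satisfies $\mu c_k=\mu$. Its kernel is spanned by the elements $v\otimes m-1\otimes vm$, each of which is killed by $c_k$ for large $k$. Hence $\mu$ induces an isomorphism
$$\operatorname{colim}\bigl(U\otimes M\xrightarrow{c_1}U\otimes M\xrightarrow{c_2}\cdots\bigr)\cong M .$$

We now use the elements $u_{ki}$ to build $\Phi$, and the elements $u'_{ki}$ to build $X(M)$. Let $\Phi(X)$ be the colimit of copies of $U\otimes H(X)$ along the $U$-linear maps
$$\beta_k(u\otimes h)=\sum_j uu_{kj}\otimes b_{kj}h .$$
Since $U$ is free as an abelian group, $\Phi$ is a homology theory.

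Choose an $\mathbf F_p$-basis of $M$, and let $M\odot E_k$ be the coproduct of copies of $E_k$ indexed by this basis. Then $H(M\odot E_k)=M\otimes H(E_k)$. The action of $u'_{ki}$ on $M$ has a matrix with finitely many nonzero entries in each column. Lift its entries to $\{0,\ldots,p-1\}$ and multiply them by $a_{ki}$. This defines a map $u'_{ki}\odot a_{ki}$, and we put
$$\alpha_k=\sum_i u'_{ki}\odot a_{ki}:\ M\odot E_{k-1}\to M\odot E_k .$$
Let $X(M)$ be the telescope of the $\alpha_k$.

The module $\Phi(X(M))$ is a colimit, indexed by $\mathbf N\times\mathbf N$, of the modules $U\otimes M\otimes H(E_k)$. We compute it along the diagonal, where the $k$th map sends $u\otimes m\otimes h$ to
$$\sum_{i,j}uu_{kj}\otimes u'_{ki}m\otimes b_{kj}H(a_{ki})h=c_k(u\otimes m)\otimes w_kh .$$
The colimit is therefore $M\otimes\Omega$, whichever basis was chosen. □

For an admissible class $\mathcal B$, define
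$$\mathcal L(\mathcal B)=\{X\in\mathcal T\mid\Phi(X)\in\mathrm{Filt}(\mathcal B)\}.$$
This is a localizing subcategory. Indeed, if $Z$ is the cofiber of a map $f$, then $\Phi(Z)$ is an extension of $\ker\Phi(f)$ by $\operatorname{coker}\Phi(f)$, and Theorem 2.2 applies. It contains $X(M)$ for every $M\in\mathcal B$.

*Proof of Theorem* 1.2, *assuming Theorem* 4.2. Let $I$ be a set. Apply Theorem 3.1 to the constant sequences in a rigid set of graphs indexed by $I$. We get an admissible family $(M_i)_{i\in I}$. Put $X_i=X(M_i)$ and $\mathcal B_i=\{M_j\mid j\ne i\}$. Then $\mathcal L(\mathcal B_i)$ contains $X_j$ for all $j\ne i$.

A nonzero module in $\mathrm{Filt}(\mathcal B_i)$ contains a copy of some $M_j$ with $j\ne i$, namely the first nonzero term of its filtration. But there is no nonzero map from such an $M_j$ to a sum of copies of $M_i$. So $X_i\notin\mathcal L(\mathcal B_i)$, and the family $(X_i)$ is independent. □

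*Proof of Corollary* 1.3. In a compactly generated category, the localizing subcategory generated by any set of objects is the kernel of a localization functor [19, §7]. Given an independent family $(X_i)$, let $L_i$ have kernel $\mathrm{loc}(X_j\mid j\ne i)$, and put $Z_i=L_iX_i$. Then $Z_i\ne0$, and $[X_j,Z_i]_*=0$ exactly when $j\ne i$. So the functors $L_i$ are pairwise nonisomorphic, the subcategories $X_i^\perp$ are distinct, and the classes ${}^\perp Z_i$ are distinct. The last assertion follows because the Bousfield classes form a set [22]. □

*Proof of Theorem* 1.4, *assuming Theorem* 4.2. It is proved in [5] that Vopěnka's principle implies (b) and (e) in the homotopy category of any stable combinatorial model category. Each $\mathcal T$ is of this form; for comodules see [15, §2.5]. We have just recalled that (b) implies (c). The kernel of a localization is the left orthogonal of its image, so (c) implies (d). Clearly (e) implies (d).

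It remains to show that (d) fails if there is a rigid proper class $\mathcal G$. The counting argument we use is adapted from one in the theory of cotorsion pairs; see [28].

Let $\mathcal B$ consist of all the modules $M_{\mathbf G}$ of Theorem 3.1, and let $\mathcal L=\mathcal L(\mathcal B)$. Let $M'=\mathbf F_p^{(\mathbf N)}$, with its standard basis, and let $M''=\mathbf F_p$, with $K$ acting as zero. A nonzero sum of copies of $M''$ is not separated. So $X(M'')\notin\mathcal L$, by Lemma 2.3. We will show that
$$[X(M''),Z]_*=0\quad\text{for every } Z\in\mathcal L^\perp .$$
This implies that $\mathcal L$ is not of the form ${}^\perp\mathcal Z$.

Fix such a $Z$. For a module $M$ with a chosen basis, put
$$D(M)=\prod_{k\ge0}\ \prod_{s\in\mathbf Z}\,[\Sigma^s(M\odot E_k),Z].$$
The telescope $X(M)$ is the cofiber of the map $1-\mathrm{shift}$ on $\coprod_kM\odot E_k$. This map induces an endomorphism $d_M$ of $D(M)$, and $[X(M),Z]_*=0$ if and only if $d_M$ is bijective.

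The members of $\mathcal G$ are pairwise nonisomorphic, so their cardinalities are unbounded. Choose a sequence $\mathbf G$ with $G_0$ infinite, $|G_0|\ge|D(M')|$, and $|G_{n+1}|\ge2^{|G_n|}$. Then $V=V_{\mathbf G}$ has dimension $\lambda=\sum_n|G_n|$, and
$$2^\lambda=\prod_n2^{|G_n|}\le\lambda^{\aleph_0}\le 2^\lambda.$$
So $\overline V$ has dimension $2^\lambda$. In the sequence $(*)$ for $M=M_{\mathbf G}$, the submodule is therefore a sum of $\lambda$ copies of $M'$, and the quotient is a sum of $2^\lambda$ copies of $M''$.

Extend the resulting basis of the submodule to a basis of $M$. The matrices defining the $\alpha_k$ are then block triangular. We obtain an exact sequence
$$0\to D(M'')^{2^\lambda}\to D(M)\to D(M')^{\lambda}\to0$$
compatible with the endomorphisms $d$. Since $X(M)\in\mathcal L$, the map $d_M$ is bijective. The snake lemma shows that $d_{M''}$ is injective and that
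$$(\ker d_{M'})^{\lambda}\cong(\operatorname{coker}d_{M''})^{2^\lambda}.$$
The left side has at most $\lambda^\lambda=2^\lambda$ elements. The right side is zero or has at least $2^{2^\lambda}$ elements. Hence $d_{M''}$ is bijective, as required. □

## 5. Proof of Theorem 4.2

In this section we construct the paired systems. Each of our categories comes with the following data.

(1) A graded or bigraded polynomial ring $P$, a nonzero commutative ring $\Gamma$, and ring maps $\eta_L,\eta_R:P\to\Gamma$. The ring $\Gamma$ is free over $P$ via $\eta_L$, and we use $\eta_L$ to regard $P$ as a subring.

(2) A homology theory $H$ on which each homogeneous $b\in P$ acts as an operation.

(3) For each ideal $J$ containing $p$ and generated by a homogeneous regular sequence, an object $E(J)$ with $H(E(J))\cong\Gamma/J\Gamma$. Each homogeneous $a\in P$ gives a map $E(J)\to\Sigma^{-|a|}E(J)$. On $H(E(J))$, the map $a$ induces multiplication by $\eta_L(a)$, and the operation $b$ induces multiplication by $\eta_R(b)$.

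We identify these data below. First we say what we need from them.

LEMMA 5.1. *Suppose that $J$ is as in* (3), *and that there are homogeneous elements $a_{ni},b_{ni},w_n\in P$, for $n\ge1$ and $i=1,2$, such that*

(a) *$a_{n1}$ and $a_{n2}$ have the same degree,*

(b) *$a_{ni}b_{nj}\equiv\delta_{ij}w_n$ modulo $J$,*

(c) *$\eta_R(b_{ni})\equiv b_{ni}$ modulo $J\Gamma$, and*

(d) *$w_1w_2\cdots w_n\notin J$.*

*Then $\mathcal T$ has a paired system.*

*Proof.* Let $E_n$ be $E(J)$, desuspended by $|a_{11}|+\cdots+|a_{n1}|$. By (a), both $a_{n1}$ and $a_{n2}$ give maps $E_{n-1}\to E_n$. Conditions (b) and (c) give the relations in Definition 4.1. By freeness, $P/J$ embeds in $\Gamma/J\Gamma$, so (d) shows that $1$ has nonzero image in $\Omega$. □

*The polynomial ring.* Take $P=\Gamma=\mathbf F_p[x_1,x_2,\ldots]$ in degree zero, with $\eta_L=\eta_R$ the identity. Let $H$ be total homology, and let $E(J)=P/J$. Lemma 5.1 applies with
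$$J=(x_1^2,x_2^2,\ldots),\qquad a_{n1}=b_{n2}=x_{2n-1},\qquad a_{n2}=b_{n1}=x_{2n},\qquad w_n=x_{2n-1}x_{2n}.$$

*Spectra.* Take $P=MU_*$, $\Gamma=\pi_*(MU\wedge MU)$, and $H(X)=\bigoplus_s\pi_s(X\wedge MU)$. Let $E(J)$ be the $MU$-module $MU/J$, whose homotopy is $MU_*/J$ [12, V.1]. It is $p$-local, since $p\in J$. Property (3) follows from the natural isomorphism $\pi_*(E\wedge MU)\cong E_*\otimes_{MU_*}\Gamma$ for $MU$-modules $E$ [2, Part III].

Let $v_m\in MU_{2(p^m-1)}$ be the coefficient of $z^{p^m}$ in the $p$-series $[p](z)$. We use two standard facts [20]. The elements $v_1,v_2,\ldots$ are part of a set of polynomial generators of $MU_*/p$, and $\eta_R(v_m)\equiv v_m$ modulo $(p,v_1,\ldots,v_{m-1})\Gamma$. If $q$ is a power of $p$, it follows that
$$(**)\qquad \eta_R(v_m^q)\equiv v_m^q \pmod{(p,v_1^q,\ldots,v_{m-1}^q)\Gamma}.$$

We define ideals $J_n$ inductively, starting from $J_0=(p)$. The ideal $J_n$ will be generated by $p$ and one power of each of $v_1,\ldots,v_{2n}$. Given $J_{n-1}$, choose a power $q$ of $p$ with $v_m^q\in J_{n-1}$ for $1\le m\le 2n-2$. Put
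$$x=v_{2n-1}^q,\qquad y=v_{2n}^q,\qquad r=p^{2n-1}-1,\qquad s=p^{2n}-1,$$
and let $J_n=J_{n-1}+(x^{s+1},y^{s+2})$. Define
$$a_{n1}=y^r,\quad a_{n2}=x^s,\quad b_{n1}=x^sy^{s+1-r},\quad b_{n2}=y^{s+1},\quad w_n=x^sy^{s+1}.$$
Let $J=\bigcup_nJ_n$. We check the conditions of Lemma 5.1.

Both $a_{n1}$ and $a_{n2}$ have degree $2qrs$, which gives (a). We have $a_{n1}b_{n1}=a_{n2}b_{n2}=w_n$. The products $a_{n1}b_{n2}$ and $a_{n2}b_{n1}$ are divisible by $y^{s+2}$ and $x^{s+1}$ respectively. This gives (b).

By $(**)$, modulo $J_{n-1}\Gamma$ we have $\eta_R(x)\equiv x$ and $\eta_R(y)\equiv y+xg$ for some $g\in\Gamma$. Since $x^{s+1}\in J$, it follows that $\eta_R(b_{n1})\equiv b_{n1}$. Since $s+1$ is a power of $p$, we also have
$$\eta_R(b_{n2})\equiv y^{s+1}+x^{s+1}g^{s+1}\equiv b_{n2}.$$
This gives (c). Finally, $w_1\cdots w_n$ is a monomial in which each $v_m$ has smaller exponent than in the corresponding generator of $J$. This gives (d).

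*The Steenrod algebra.* Let $B$ be the sub-Hopf algebra of $A$ dual to $\mathbf F_2[\xi_3,\xi_4,\ldots]/(\xi_3^8,\xi_4^8,\ldots)$. By [23, 2.1 and 2.4], it is elementary and normal, and
$$P=H^*(B;\mathbf F_2)=\mathbf F_2[h_{ts}\mid t\ge3,\ 0\le s\le2],\qquad |h_{ts}|=(1,2^s(2^t-1)).$$
Restriction $\mathrm{Stable}(A)\to\mathrm{Stable}(B)$ has a right adjoint $R=A_*\,\square_{B_*}(-)$. Both functors are exact and preserve coproducts. Let $H(X)$ be the sum of the bigraded homotopy groups of the restriction of $X$. This theory is represented by the ring object $HB=R(S_B)$, where $S_B$ is the unit of $\mathrm{Stable}(B)$.

Because $B$ is normal, $(P,\Gamma)$ with $\Gamma=H(HB)$ is a split Hopf algebroid [24, §1.4]. That is, $\Gamma\cong(A/\!/B)_*\otimes P$, one unit is $h\mapsto1\otimes h$, the other is the coaction on $P$, and $\Gamma$ is free over $P$ via either. For $Y\in\mathrm{Stable}(B)$, the natural map
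$$\pi_{**}Y\otimes_P\Gamma\to H(RY)$$
is an isomorphism, since both sides are homology theories and they agree on the spheres. Let $Y(J)$ be the telescope of the finite smash products of the cofibers of the generators of $J$. Then $\pi_{**}Y(J)=P/J$, and $E(J)=RY(J)$ has property (3).

Palmieri's formula for the coaction [23, Theorem 1.3 and §2] sends $h_{ts}$ to $1\otimes h_{ts}$ plus terms involving generators $h_{ij}$ with $i<t$. By induction on $t$, the images of these generators under $\eta_L$ and under $\eta_R$ generate the same ideal of $\Gamma$. Hence
$$\eta_R(h_{ts})\equiv h_{ts}\pmod{(h_{ij}\mid i<t)\Gamma}.$$

Start from $J_0=0$. Given $J_{n-1}$, let $t=n+2$, and choose a power $q$ of $2$ with $h_{ij}^q\in J_{n-1}$ for all $i<t$. Put $x=h_{t0}^q$, $y=h_{t1}^q$ and $z=h_{t2}^q$. The two units agree on $x$, $y$ and $z$ modulo $J_{n-1}\Gamma$. Define
$$J_n=J_{n-1}+(x^3,y^4,z^2),\quad a_{n1}=b_{n2}=x^2z,\quad a_{n2}=b_{n1}=y^3,\quad w_n=x^2y^3z .$$
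Both $x^2z$ and $y^3$ have bidegree $(3q,\,6q(2^t-1))$, and their squares lie in $J_n$. The monomial $w_1\cdots w_n$ does not lie in $J=\bigcup_n J_n$. So Lemma 5.1 applies, and Theorem 4.2 is proved. □

*Remark.* In $\mathrm{Stable}(A)$ the theory $\Phi$ is unchanged by the internal shift. So the subcategories $\mathcal L(\mathcal B)$ are closed under that shift, and hence are tensor ideals. Theorems 1.2 and 1.4 therefore remain true if one considers only subcategories closed under the internal shift.

## 6. Smash nilpotence

In this section we prove Theorems 1.5 and 1.6.

A map of spectra is *phantom* if its composite with every map from a finite spectrum is null. We use two facts from [9]: the smash product of a phantom map with any spectrum is phantom, and the composite of two phantom maps is null. Call a spectrum *countable* if it is the telescope of a sequence of finite spectra. Up to equivalence there are countably many finite spectra, with countably many maps between them, so there are at most $2^{\aleph_0}$ countable spectra. Recall also that a localizing subcategory of $\mathrm{SH}$ is closed under smashing with any spectrum.

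LEMMA 6.1. *Let $\mathcal L$ be localizing, and let $X\in\mathcal L$. Every map from a finite spectrum $F$ to $X$ factors through a countable spectrum $N$ with $N\wedge N\in\mathcal L$.*

*Proof.* We construct finite spectra $F=F_0\to F_1\to\cdots$ with compatible maps to $X$. For each $n$, only countably many maps $F'\to F_n$ from finite spectra become null in $X$. We treat all of these in turn, by a diagonal enumeration. To treat one at stage $m\ge n$, let $F_{m+1}$ be the cofiber of $F'\to F_n\to F_m$, and extend the map to $X$ over it.

Let $N$ be the telescope, and choose a compatible map $N\to X$. A map from a finite spectrum to $N$ that becomes null in $X$ is already null. So the fiber $f:Y\to N$ of $N\to X$ is phantom. Hence $f\wedge f=(1\wedge f)(f\wedge1)$ is null, and $N\wedge N$ is a retract of its cofiber. That cofiber is an extension of $N\wedge X$ by $X\wedge Y$, so it lies in $\mathcal L$. □

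*Proof of Theorem* 1.5. Let $\mathcal L$ be radical, and let $X\in\mathcal L$. By Lemma 6.1, there is a map $W\to X$, with $W$ a wedge of countable members of $\mathcal L$, through which every map from a finite spectrum factors. The map from $X$ to the cofiber $X_1$ is phantom, and $X_1\in\mathcal L$. Repeat the construction to get $W_1\to X_1\to X_2$.

The composite $X\to X_2$ is null, so $X$ is a retract of its fiber. That fiber is an extension of $W_1$ by $W$. Hence $\mathcal L$ is generated by its countable members, and the other assertions follow. □

*Proof of Theorem* 1.6. Choose powers $q_1,q_2,\ldots$ of $p$ with $q_n\ge nq_{n-1}$, and put $z_n=v_n^{q_n}$. For $k\ge1$, let
$$J(k)=(p,z_1^{k+1},z_2^{k+1},\ldots),\qquad E^k=MU/J(k).$$
The group $\pi_*(E^k\wedge MU^{\wedge j})$ is a nonzero free module over $MU_*/J(k)$. If $n>k$, then by $(**)$ the element $z_n$ acts on it in the same way through each of the $j+1$ smash factors.

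For a set $S$ of positive integers and an $MU$-module $Y$, let $Y_S$ be the telescope whose $n$th map is $z_n$ if $n\in S$, and the identity otherwise.

For (b), let $T=MU_S$, where $S$ is the set of all positive integers. Then $\pi_*(E^k\wedge T^{\wedge j})$ is the colimit of the free module above along the elements $z_n^j$ with $n>k$. It vanishes exactly when $j>k$. So the spectra $E^k$ distinguish the smash powers of $T$.

For (a), the same calculation shows that $E^1_S\wedge MU_{S'}=0$ exactly when $S\cap S'$ is infinite. Choose infinite sets $S_t$, for $t\in\mathbf R$, with pairwise finite intersections, and let $S'_t$ be the complement of $S_t$. Then $E^1_{S_t}\wedge MU_{S'_u}$ is nonzero exactly when $t=u$. Therefore the wedges $\bigvee_{t\in I}E^1_{S_t}$, for $I\subseteq\mathbf R$, have distinct Bousfield classes. The matching upper bound is Ohkawa's theorem; see [10]. □

### References

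[1] J. Adámek and J. Rosický, *Locally Presentable and Accessible Categories*, Cambridge Univ. Press, 1994.

[2] J. F. Adams, *Stable Homotopy and Generalised Homology*, Univ. of Chicago Press, 1974.

[3] S. Balchin and G. Stevenson, Big categories, big spectra, preprint, 2021.

[4] D. Benson, S. B. Iyengar and H. Krause, Stratifying modular representations of finite groups, *Ann. of Math.* **174** (2011).

[5] C. Casacuberta, J. J. Gutiérrez and J. Rosický, Are all localizing subcategories of stable homotopy categories coreflective?, *Adv. Math.* **252** (2014).

[6] C. Casacuberta and A. Neeman, Brown representability does not come for free, *Math. Res. Lett.* **16** (2009).

[7] C. Casacuberta, D. Scevenels and J. H. Smith, Implications of large-cardinal principles in homotopical localization, *Adv. Math.* **197** (2005).

[8] S. U. Chase, Direct products of modules, *Trans. Amer. Math. Soc.* **97** (1960).

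[9] J. D. Christensen and N. P. Strickland, Phantom maps and homology theories, *Topology* **37** (1998).

[10] W. G. Dwyer and J. H. Palmieri, Ohkawa's theorem: there is a set of Bousfield classes, *Proc. Amer. Math. Soc.* **129** (2001).

[11] W. G. Dwyer and J. H. Palmieri, The Bousfield lattice for truncated polynomial algebras, *Homology Homotopy Appl.* **10** (2008).

[12] A. D. Elmendorf, I. Kriz, M. A. Mandell and J. P. May, *Rings, Modules, and Algebras in Stable Homotopy Theory*, Amer. Math. Soc., 1997.

[13] M. J. Hopkins and J. H. Smith, Nilpotence and stable homotopy theory II, *Ann. of Math.* **148** (1998).

[14] M. Hovey, Cohomological Bousfield classes, *J. Pure Appl. Algebra* **103** (1995).

[15] M. Hovey, *Model Categories*, Amer. Math. Soc., 1999.

[16] M. Hovey, Algebraic topology problem list: axiomatic stable homotopy theory, www-users.cse.umn.edu/~tlawson/hovey/axiomatic.html.

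[17] M. Hovey and J. H. Palmieri, The structure of the Bousfield lattice, *Contemp. Math.* **239** (1999).

[18] M. Hovey, J. H. Palmieri and N. P. Strickland, Axiomatic stable homotopy theory, *Mem. Amer. Math. Soc.* **128** (1997).

[19] H. Krause, Localization theory for triangulated categories, in *Triangulated Categories*, Cambridge Univ. Press, 2010.

[20] P. S. Landweber, Annihilator ideals and primitive elements in complex bordism, *Illinois J. Math.* **17** (1973).

[21] A. Neeman, The chromatic tower for $D(R)$, *Topology* **31** (1992).

[22] T. Ohkawa, The injective hull of homotopy types with respect to generalized homology functors, *Hiroshima Math. J.* **19** (1989).

[23] J. H. Palmieri, Quillen stratification for the Steenrod algebra, *Ann. of Math.* **149** (1999).

[24] J. H. Palmieri, Stable homotopy over the Steenrod algebra, *Mem. Amer. Math. Soc.* **151** (2001).

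[25] A. J. Przeździecki, An almost full embedding of the category of graphs into the category of abelian groups, *Adv. Math.* **257** (2014).

[26] D. Quillen, The spectrum of an equivariant cohomology ring I, II, *Ann. of Math.* **94** (1971).

[27] C. M. Ringel, Representations of $K$-species and bimodules, *J. Algebra* **41** (1976).

[28] J. Šaroch, Approximations and Mittag-Leffler conditions: the tools, *Israel J. Math.* **226** (2018).

[29] G. Stevenson, Derived categories of absolutely flat rings, *Homology Homotopy Appl.* **16** (2014).

[30] P. Vopěnka, A. Pultr and Z. Hedrlín, A rigid relation exists on any set, *Comment. Math. Univ. Carolinae* **6** (1965).

[31] F. L. Wolcott, Variations of the telescope conjecture and Bousfield lattices for localized categories of spectra, *Pacific J. Math.* **276** (2015).
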